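\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tb}{t_{\mathbf{b}}}
\newcommand{\xb}{x_{\mathbf{b}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_m}

\begin{document}

\title[Stability of the Tolman--Ehrenfest equilibrium]{Stability of the Tolman--Ehrenfest equilibrium for the Boltzmann equation on stationary spacetimes}
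\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A relativistic gas in a stationary gravitational field has a thermal equilibrium whose temperature is inversely proportional to the length of the timelike Killing field. We prove that this equilibrium is nonlinearly asymptotically stable for the general relativistic Boltzmann equation of massive hard-ball particles. The result holds on every stationary background that is spatially compact or asymptotically flat, with or without diffusely reflecting walls. No smallness, further symmetry, non-trapping or convexity is imposed on the geometry. Convergence is exponential in the compact case and algebraic in the asymptotically flat case. When the walls of a container slightly violate the Tolman--Ehrenfest law, the gas converges instead to a steady state that is not in local equilibrium. The main tool is a Korn inequality for the Killing operator of the four-dimensional spacetime.
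\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tolman and Ehrenfest \cite{TE} found in 1930 that matter in thermal equilibrium in a gravitational field is not isothermal: what is constant is the product of the temperature and the redshift factor. Kinetic theory explains this law. A local Maxwell--J\"uttner distribution of massive particles solves the Boltzmann equation exactly when its fugacity is constant and its inverse temperature vector is a timelike Killing field, cf.~\cite{TW,Is,CK,AGS}. This identifies the equilibria, but it does not say whether a gas approaches them. In this paper we prove that it does, for small perturbations, in three settings: a container, a closed stationary universe, and the field of an isolated body. The gravitational field is prescribed and may be arbitrarily strong.

\subsection{The problem}

Let $\Sigma$ be a connected smooth three-manifold with compact, possibly empty, boundary. By a stationary spacetime we mean $\R\times\Sigma$ with a metric
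\begin{equation}\label{metric}
\bg=-N^2\dd t^2+h_{ij}(\mathrm{d}x^i+\beta^i\dd t)(\mathrm{d}x^j+\beta^j\dd t),\qquad N>|\beta|_h,
\end{equation}
where $N,\beta,h$ are independent of $t$ and smooth up to $\p\Sigma$. The Killing field $\xi=\p_t$ is timelike, with length $V=(N^2-|\beta|_h^2)^{1/2}$. We consider two cases.
\begin{itemize}
\item[(C)] $\Sigma$ is compact.
\item[(AF)] Outside a compact set, $\Sigma$ consists of finitely many ends $\{x\in\R^3:|x|>R_0\}$, at least one. In each of them, with $\eta$ the Minkowski metric,
\[
|\bg-\eta|+|x||\p\bg|+|\p^2\bg|+|\p^3\bg|\to0\quad\text{as }|x|\to\infty.
\]
\end{itemize}

The particle mass, the speed of light and Boltzmann's constant are set to one. A four-momentum $\bp$ is parametrized by its spatial covector $p\in T_x^*\Sigma$. Put
\[
p^0=\sqrt{1+|p|_h^2},\qquad H(x,p)=-\bg(\xi,\bp)=Np^0-\beta^ip_i,\qquad v=\p_pH.
\]
Timelike geodesics parametrized by $t$ are the trajectories of the Hamiltonian $H$. The Boltzmann equation for $F(t,x,p)\ge0$ is
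\begin{equation}\label{boltz}
DF:=\p_tF+\p_pH\cdot\p_xF-\p_xH\cdot\p_pF=Q(F,F),
\end{equation}
where, in an orthonormal frame,
\[
Q(F,G)=\frac N{p^0}\iiint(4+\varrho^2)\,\sigma(\varrho,\vartheta)\,\delta^4(\bp+\bq-\bp'-\bq')\big[F(p')G(q')-F(p)G(q)\big]\frac{\mathrm{d}q}{q^0}\frac{\mathrm{d}p'}{p'^0}\frac{\mathrm{d}q'}{q'^0}.
\]
Here $\varrho$ is the length of $\bp-\bq$ and $\vartheta$ is the scattering angle. The cross section is Borel, is invariant under $\vartheta\mapsto\pi-\vartheta$, and satisfies
\begin{equation}\label{cross}
c\,\frac{\varrho}{1+\varrho}\le\sigma(\varrho,\vartheta)\le C
\end{equation}
for some $c,C>0$. The main example is the hard-ball model $\sigma=\mathrm{const}$.

Let $n$ be the outward unit conormal of $\p\Sigma$. Denote by $\gamma_+,\gamma_-,\gamma_0$ the sets of $(x,p)$ with $x\in\p\Sigma$ on which $v\cdot n$ is positive, negative and zero. The wall is at rest with respect to $\xi$ and has proper temperature $\Theta_{\rm w}(x)/V(x)$, with $\Theta_{\rm w}>0$ continuous. Diffuse reflection means that
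\begin{equation}\label{bc}
F|_{\gamma_-}=M(x,p)\int_{v\cdot n>0}F\,v\cdot n\dd p,\qquad M=c_{\rm w}(x)e^{-H/\Theta_{\rm w}(x)},\qquad\int_{v\cdot n<0}M|v\cdot n|\dd p=1.
\end{equation}

Fix $\alpha\in\R$ and $\Theta>0$. The \emph{Tolman--Ehrenfest equilibrium} is
\[
J(x,p)=e^{\alpha-H(x,p)/\Theta}.
\]
At each point it is a Maxwell--J\"uttner distribution with four-velocity $\xi/V$ and temperature $\Theta/V$. It solves \eqref{boltz}. Since $\int Jv\dd p=0$, it also satisfies \eqref{bc} when $\Theta_{\rm w}\equiv\Theta$.

Write $F=J+\sqrt Jf$ and define
\[
\Gamma(f,g)=\tfrac12J^{-1/2}\big[Q(\sqrt Jf,\sqrt Jg)+Q(\sqrt Jg,\sqrt Jf)\big],\qquad Lf=-2\Gamma(\sqrt J,f).
\]
For $x\in\p\Sigma$ let $j(x)=\int_{v\cdot n>0}J\,v\cdot n\dd p$, and let $\mathrm{d}\mu_x=j^{-1}J\,v\cdot n\dd p$ be the corresponding probability measure on $\{v\cdot n>0\}$. With
\[
z_f(t,x)=\int fJ^{-1/2}\dd\mu_x,\qquad\zeta=\frac{jM-J}{\sqrt J},
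\]
the problem becomes
\begin{equation}\label{feq}
Df+Lf=\Gamma(f,f),\qquad f|_{\gamma_-}=z_f\sqrt J+(1+z_f)\zeta,\qquad f(0)=f_0.
\end{equation}
Note that $\zeta=0$ when $\Theta_{\rm w}\equiv\Theta$. All boundary conditions are void if $\p\Sigma=\emptyset$.

Earlier work falls into four groups.

\begin{itemize}
\item \textbf{Minkowski spacetime.} Glassey and Strauss proved stability of the J\"uttner state in the torus and in the whole space \cite{GS1,GS2}, and Strain \cite{St} treated soft potentials. Wang and Xiao \cite{WX} constructed exponentially stable steady states for hard balls in bounded domains with nearly isothermal diffuse walls. They require the speed of light to be large compared with the thermal speed.

\item \textbf{Curved spacetimes.} Local solutions go back to \cite{Bi,BC}, and global spatially homogeneous solutions are known in cosmological models, see for instance \cite{Le}. The work closest to ours is that of Strain, Taylor and Velozo Ruiz \cite{STV}. They prove stability of Maxwell--J\"uttner states under spatially dependent perturbations for massless hard balls on FLRW spacetimes with flat toroidal slices. Those backgrounds expand, but they are spatially homogeneous and conformally flat.

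\item \textbf{External forces and manifolds.} For the Newtonian equation, Guo's $L^2$--$L^\infty$ method \cite{Gu} was extended to large potentials by Kim \cite{Ki} in the torus, and by Kim and Lee \cite{KL} in bounded domains. Non-isothermal walls are treated in \cite{EGKM}. Han-Kwan and L\'eautaud \cite{HL} studied the linear Boltzmann equation, which conserves only mass, on compact Riemannian manifolds.

\item \textbf{Unbounded domains with walls.} For the Newtonian equation without forces, exterior domains were treated by means of $L^6$ estimates in \cite{EGM,Ju}. Chen, Duan and Zhang \cite{CDZ} treated an infinite layer by a partial Fourier transform.
\end{itemize}

We know of no global stability theorem for a non-vacuum equilibrium of \eqref{boltz} on a spatially inhomogeneous spacetime, even for a gas between two spheres in the Schwarzschild field. In general there is no spatial translation symmetry. Geodesics focus, and they may be trapped at arbitrarily large distances. Moreover, when $\beta\ne0$ the equilibrium is not even in $p$, so the usual parity cancellations in the macroscopic equations are lost.

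\subsection{Main results}

Fix $0<\theta<\frac12$ and set
\[
w=e^{\theta H/\Theta},\qquad\|f\|_\cX=\|wf\|_\infty+\|f\|,
\]
where $\|\cdot\|$ is the norm of $L^2(\mathrm{d}x\dd p)$. Solutions are mild solutions in the sense of Definition \ref{def:mild}. Uniqueness holds among those for which $wf$ is bounded on bounded time intervals.

For a pair $u=(a,b)$ consisting of a function and a one-form on spacetime, write $u[\bp]=a+b(\bp)$. In case (C) define the finite-dimensional space
\[
\cN=\begin{cases}\{(a,b):a\in\R,\ b\text{ is a Killing one-form of }\bg\},&\p\Sigma=\emptyset,\\ \{(a,0):a\in\R\},&\p\Sigma\ne\emptyset.\end{cases}
\]
For small $u\in\cN$, the Maxwell--J\"uttner state $J_u=Je^{u[\bp]}$ solves \eqref{boltz} and \eqref{bc} with $\Theta_{\rm w}\equiv\Theta$.

\begin{theorem}\label{thm:C}
Assume {\rm(C)} and $\Theta_{\rm w}\equiv\Theta$. There are $\delta,\lambda,C>0$ with the following property. If $F_0=J+\sqrt Jf_0\ge0$ and $\|wf_0\|_\infty\le\delta$, then \eqref{feq} has a unique global solution, $F=J+\sqrt Jf$ is nonnegative, and
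\[
\big\|wJ^{-1/2}\big(F(t)-J_{u_*}(t)\big)\big\|_\infty\le Ce^{-\lambda t}\|wf_0\|_\infty,\qquad t\ge0.
\]
Here $u_*$ is the unique small element of $\cN$ such that
\begin{equation}\label{charges}
\iint(F_0-J_{u_*})\,u[\bp]\dd p\dd x\,\Big|_{t=0}=0\quad\text{for all }u\in\cN.
\end{equation}
\end{theorem}

\begin{remark}
When there is a wall, the limit is the multiple of $J$ with the same particle number as $F_0$. When there is none, the limit may depend on time, because Killing fields need not commute with $\xi$. This happens in the Einstein static universe seen from a slowly rotating frame.
\end{remark}

In case (AF) the gas fills all of space and has positive density at infinity.

\begin{theorem}\label{thm:AF}
Assume {\rm(AF)} and $\Theta_{\rm w}\equiv\Theta$. There are $\delta,C>0$ with the following property. If $F_0=J+\sqrt Jf_0\ge0$ and $\|f_0\|_\cX\le\delta$, then \eqref{feq} has a unique global solution, $F$ is nonnegative, and
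\[
\|f(t)\|\le C\|f_0\|,\qquad\|wf(t)\|_\infty\le C(1+t)^{-1/4}\|f_0\|_\cX,\qquad t\ge0.
\]
Moreover $\|f(t)\|\to0$ as $t\to\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:AF} covers the Schwarzschild and Kerr metrics outside any wall that encloses the horizon and the ergoregion. It also covers smooth asymptotically flat metrics of the form \eqref{metric} with no wall at all. Theorem \ref{thm:C} covers corotating containers inside the Kerr ergoregion, provided $\xi=\p_t+\Omega\p_\varphi$ is timelike on the container. No spatial localization of the data beyond $L^2$ is assumed. We do not claim that the exponent $1/4$ is optimal.
\end{remark}

\begin{remark}
Define the temperature $T_F(t,x)$ of the gas as the ratio of pressure to particle density measured by the observer $\xi/V$. If there is a wall or an asymptotically flat end, the two theorems give $\sup_x|V(x)T_F(t,x)-\Theta|\to0$. Thus the Tolman--Ehrenfest law is reached dynamically.
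\end{remark}

The last result describes what happens when the wall does not obey this law.

\begin{theorem}\label{thm:wall}
Assume {\rm(C)} and $\p\Sigma\ne\emptyset$, and put $\e_{\rm w}=\sup|\Theta_{\rm w}-\Theta|$. There are $\delta,\delta',\lambda,C>0$ such that the following holds if $\e_{\rm w}\le\delta'$.
\begin{itemize}
\item[(i)] There is a stationary solution $F_s=J+\sqrt Jf_s\ge0$ with $\iint\sqrt Jf_s=0$ and $\|wf_s\|_\infty\le C\e_{\rm w}$.
\item[(ii)] If $F_0\ge0$, $\iint\sqrt Jf_0=0$ and $\|wf_0\|_\infty\le\delta$, then \eqref{feq} has a unique global solution, $F\ge0$, and
\[
\|w(f(t)-f_s)\|_\infty\le Ce^{-\lambda t}\|w(f_0-f_s)\|_\infty.
\]
\item[(iii)] $F_s(x,\cdot)$ is a Maxwell--J\"uttner distribution for almost every $x$ if and only if $\Theta_{\rm w}$ is constant on all of $\p\Sigma$.
\end{itemize}
\end{theorem}

\begin{remark}
The temperature $\Theta$ is arbitrary. Hence, already in Minkowski spacetime, Theorem \ref{thm:wall} removes the assumption in \cite{WX} that the speed of light is large. Unlike \cite{WX}, we do not track the constants in the Newtonian limit. We also do not treat self-gravitation, or cross sections outside \eqref{cross}.
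\end{remark}

\subsection{Proof strategy}

We work in the $L^2$--$L^\infty$ framework of \cite{Gu}. The energy inequality controls only the component of $f$ orthogonal to $\ker L$. We write the other component as $(a+b(\bp))\sqrt J$ and keep $b$ as a one-form on spacetime, without splitting it into velocity and temperature. Fourteen moments of the equation then bound $\mathrm{d}a$ and the symmetrized covariant derivative of $b$ in $H^{-1}$ of spacetime. By Korn's inequality, which does not depend on the signature of the metric, $b$ is close to a Killing field on each time slab. A wall, the conservation laws, or decay at infinity then eliminates that Killing field.

Spatial Korn inequalities appear in kinetic theory in \cite{DV,BCMT}, and estimating the macroscopic part by test functions is the method of \cite{EGKM}. Scalar space-time inequalities in negative norms were used for Fokker--Planck equations in \cite{AAMN,CLW}. Our estimate is a tensorial, covariant relative of the latter.

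On a noncompact slice the macroscopic dissipation degenerates at low frequency. For solutions without spatial derivatives in a flat layer, it was obtained in \cite{CDZ} by duality, with the Fourier weight $|k|/\sqrt{1+|k|^2}$. In $\R^3$ this weight describes the space $L^2+\dot H^1\subset L^2+L^6$. We prove an estimate in $L^2+L^6$ without Fourier analysis, by applying the inequalities of Korn and Hardy on half-spaces contained in the ends. As in \cite{EGM,Ju}, the $L^6$ bound is paired with an $L^3$ bound to control $\Gamma$. The decay rate comes from applying the same estimate to $f(t+1)-f(t)$.

The passage to $L^\infty$ uses the double Duhamel iteration of \cite{Vi,Gu}. As in \cite{Ki}, one has to remove the times at which the map from momentum to position degenerates. Here these are the conjugate points along timelike geodesics, which are isolated.

\subsection{Outline}

Section \ref{sec:pre} treats the collision operator and the transport problem. Sections \ref{sec:L2} and \ref{sec:Linf} contain the linear estimates in $L^2$ and $L^\infty$. The three theorems are proved in Section \ref{sec:non}.

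\subsection{Notation}

The measures $\mathrm{d}x$, $\mathrm{d}p$ and $\mathrm{d}S$ are induced by $h$, so $\mathrm{d}x\dd p$ is the Liouville measure. We set $\mathrm{d}\gamma=|v\cdot n|\dd p\dd S$ and write $|\cdot|_{\gamma_-}$ for the norm of $L^2(\gamma_-,\mathrm{d}\gamma)$. Further,
\[
|f|_2(x)=\|f(x,\cdot)\|_{L^2(\mathrm{d}p)},\qquad\|f\|_*=\big\||f|_2\big\|_{L^2(\Sigma)+L^6(\Sigma)}\le\|f\|.
\]
Spacetime tensors are measured with the Riemannian metric $\mathrm{d}t^2+h$, while $\nabla$ is the connection of $\bg$. The space $H^{-1}(U)$ is the dual of $H^1_0(U)$.

Functions on phase space are Borel and are defined at every point of $\mathcal P=T^*\Sigma^\circ\cup\gamma_+$, where $\Sigma^\circ$ is the interior of $\Sigma$. The norm $\|\cdot\|_\infty$ is the supremum. Collision terms are evaluated only at interior points.

Constants, including those implicit in $\lesssim$ and $\approx$, may depend on $\bg,\sigma,\alpha,\Theta,\theta$, but not on the time interval. In both cases (C) and (AF) we have $N\approx V\approx1$, $H\approx p^0$ and $|v|\lesssim1$.

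\section{Preliminary}\label{sec:pre}

\subsection{The collision operator}

For fixed $x$, the operator $L$ is symmetric and nonnegative in $L^2(\mathrm{d}p)$. Its kernel is the five-dimensional space of functions $u[\bp]\sqrt J$, and $\Gamma(f,g)$ is orthogonal to this space; see \cite{CK,GS1,St}. Let $\bP$ be the orthogonal projection onto $\ker L$, and put $f^\perp=f-\bP f$. If $\bP f=u[\bp]\sqrt J$, then $|\bP f|_2\approx|u|$.

The next estimates are of a known type \cite{GS1,St}. We include a proof because they are needed uniformly in $x$.

\begin{lemma}\label{lem:L}
We have $L=\nu-K$, where $0<\nu_0\le\nu(x,p)\le C$ and $K$ has a kernel $\mathbf k$ with
\begin{equation}\label{kernel}
\Big(1+\frac{w(p)}{w(q)}\Big)|\mathbf k(x,p,q)|\lesssim\frac{e^{-c|p-q|}}{p^0|p-q|}.
\end{equation}
Moreover, uniformly in $x$,
\begin{equation}\label{gap}
|Lf|_2\lesssim|f^\perp|_2,\qquad\int fLf\dd p\gtrsim|f^\perp|_2^2.
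\end{equation}
\end{lemma}

\begin{proof}
Write the loss term of $Q(F,G)$ as $F(p)\int B(x,p,q)G(q)\dd q$. In the centre-of-momentum frame one finds
\[
\iint\delta^4\,\frac{\mathrm{d}p'\dd q'}{p'^0q'^0}=\frac{2\pi\varrho}{\sqrt{4+\varrho^2}}.
\]
Since $4+\varrho^2=2(1+p^0q^0-p\cdot q)\le4p^0q^0$, assumption \eqref{cross} gives
\begin{equation}\label{B}
\varrho^2/(p^0q^0)\lesssim B\lesssim1.
\end{equation}
On the set $\{q:p\cdot q\le0,\ 2\le q^0\le3\}$ we have $\varrho^2\ge p^0q^0$. Hence $\nu=\int BJ(q)\dd q\approx1$.

For the other claims we pass to the rest frame of $\xi$. This is a boost with speed $|\beta|_h/N$, which is bounded away from one. It changes $p^0$, $|p-q|$ and $\mathrm{d}p$ by bounded factors, and it preserves $p^0Q$ and $\mathrm{d}p/p^0$. It therefore preserves $\int fLf\dd p$ and changes the distance to $\ker L$ by a bounded factor. So we may assume $N=1$, $J=e^{\alpha-\kappa p^0}$ and $w=e^{\theta\kappa p^0}$, where $\kappa=V/\Theta$ ranges over a compact subset of $(0,\infty)$.

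We have $\mathbf k=\mathbf k_2-\mathbf k_1$. The kernel $\mathbf k_1=B\sqrt{J(p)J(q)}$ satisfies \eqref{kernel} by \eqref{B}, and
\[
\mathbf k_2(p,p')=\frac2{p^0p'^0}\iint(4+\varrho^2)\,\sigma\sqrt{J(q)J(q')}\,\delta^4\,\frac{\mathrm{d}q\dd q'}{q^0q'^0}.
\]
Put $y=q^0+q'^0$. On the support of the delta function, $q-q'=p'-p$, $y\ge|p-p'|$ and $4+\varrho^2\le4p'^0y$. In bipolar coordinates with foci $0$ and $p'-p$, integration over the angle turns $\mathrm{d}q/(q^0q'^0)$ into $2\pi|p-p'|^{-1}\dd q^0\dd q'^0$. The remaining delta function fixes $q^0-q'^0$. Thus
\[
\mathbf k_2(p,p')\lesssim\frac1{p^0|p-p'|}\int_{|p-p'|}^\infty ye^{-\kappa y/2}\dd y.
\]
As $w(p)/w(p')\le e^{\theta\kappa|p-p'|}$ and $\theta<\frac12$, we obtain \eqref{kernel}. In particular $L$ is bounded, which gives the first bound in \eqref{gap}.

By \eqref{kernel}, $\mathbf 1_{|p|\le R}K$ is Hilbert--Schmidt and $\mathbf 1_{|p|>R}K$ has norm $O(1/R)$. So $K$ is compact, and by dominated convergence $L$ depends continuously on $\kappa$ in operator norm. The essential spectrum of $L$ is bounded away from zero and its kernel has dimension five. Hence its sixth min-max value is a positive continuous function of $\kappa$. This proves the second bound in \eqref{gap}.
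\end{proof}

\begin{lemma}\label{lem:G}
We have $\|w\Gamma(f,g)\|_\infty\lesssim\|wf\|_\infty\|wg\|_\infty$ and $\|\Gamma(f,g)\|\lesssim\|f\|_*\|g\|_\cX$.
\end{lemma}

\begin{proof}
Up to symmetrization, the integrand of $\Gamma$ is $\sqrt{J(q)}\,[f(p')g(q')-f(p)g(q)]$. The first bound follows from \eqref{B} and $w(p)w(q)=w(p')w(q')$.

For the second, apply the Cauchy--Schwarz inequality in the collision integral, separating the factor $\sqrt{J(q)}$. Then integrate in $p$ and exchange $(p,q)$ with $(p',q')$ in the gain term. By \eqref{B} this yields $|\Gamma(f,g)|_2\lesssim|f|_2|g|_2$. Finally, $|g|_2$ is bounded by $C\|g\|_\cX$ in $L^2\cap L^\infty\subset L^3\cap L^\infty$, and H\"older's inequality applies.
\end{proof}

\subsection{The transport problem}

Extend $h,\beta,V$ smoothly to the double of $\Sigma$, keeping (C) or (AF). The flow $\Phi_s=(X_s,P_s)$ of $H$ is then complete. It preserves $H$, $J$, $w$ and $\mathrm{d}x\dd p$. For $(x,p)\in\mathcal P$ put
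\[
\tb=\inf\{s>0:X_{-s}(x,p)\in\p\Sigma\}\in(0,\infty],\qquad\xb=X_{-\tb}(x,p).
\]
For a bounded function $\Lambda(x,p)\ge0$, consider
\begin{equation}\label{transport}
Df+\Lambda f=G,\qquad f|_{\gamma_-}=z_f\sqrt J+r,\qquad f(0)=f_0,
\end{equation}
where $r$ is given on $\gamma_-\cup\gamma_0$.

\begin{definition}\label{def:mild}
Let $E_s=\exp(-\int_0^s\Lambda\circ\Phi_{-\tau}\dd\tau)$ and
\[
\cT[f_0,G,r]=\mathbf 1_{t<\tb}E_t\,f_0\circ\Phi_{-t}+\mathbf 1_{\tb\le t}E_{\tb}\,r(t-\tb,\Phi_{-\tb})+\int_0^{\min(t,\tb)}E_s\,G(t-s,\Phi_{-s})\dd s.
\]
A mild solution of \eqref{transport} on $[0,T]$ is a function $f$ with $wf$ bounded such that
\begin{equation}\label{mild}
f=\cT[f_0,G,r]+\mathbf 1_{\tb\le t}E_{\tb}\sqrt J\,z_f(t-\tb,\xb)\quad\text{on }[0,T]\times\mathcal P.
\end{equation}
Mild solutions of \eqref{feq} are defined by taking $\Lambda=\nu$, $G=Kf+\Gamma(f,f)$ and $r=(1+z_f)\zeta$.
\end{definition}

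Formula \eqref{mild} says that $f$ solves an ordinary differential equation along every trajectory. Therefore bounded multiples of $f$ can be moved between $\Lambda f$ and $G$, and solutions can be restricted, translated and concatenated in time.

We use the standard decomposition of the Liouville measure along trajectories; see \cite{BP} and \cite[Chapter 9]{CIP}. For $y\in\gamma_-$ and $s>0$ less than the time of the next contact with the wall, the injective map
\begin{equation}\label{flowout}
(t,y,s)\mapsto(t+s,\Phi_sy)\quad\text{carries }\mathrm{d}t\dd\gamma\dd s\text{ to }\mathrm{d}t\dd x\dd p.
\end{equation}
The same holds backwards from $\gamma_+$. Since $\p_p^2H>0$, the set $\gamma_0$ is a four-dimensional manifold, so the trajectories that meet it are negligible. Consequently mild solutions are distributional solutions in the interior, and Green's formula holds for them.

We call a positive nondecreasing function $m$ on $[0,T]$ \emph{admissible} if $m(t)\le e^{\nu_0s/2}m(t-s)$ for $0\le s\le t$. We write
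\[
\tn f=\sup_{0\le t\le T}m(t)\|wf(t)\|_\infty.
\]

\begin{lemma}\label{lem:transport}
Let $\Lambda\ge\nu_0$, let $m$ be admissible, and let $wf_0,wG,wr$ be bounded. Then \eqref{transport} has a unique mild solution. With $\cT=\cT[f_0,G,r]$,
\begin{align}
\tn\cT&\lesssim m(0)\|wf_0\|_\infty+\min(T,1)\tn G+\tn r,\label{T1}\\
\tn{f-\cT}&\lesssim\sup_{t,x}m|z_\cT|\lesssim\tn\cT.\label{T2}
\end{align}
If $f_0,G\ge0$ and $r=0$, then $f\ge0$. All of this remains true if $z_f\sqrt J$ is replaced by $z_f(\sqrt J+\zeta)$ in the boundary condition, provided $\|w\zeta\|_\infty$ is small.
\end{lemma}

\begin{proof}
Estimate \eqref{T1} follows from $m(t)E_s\le e^{-\nu_0s/2}m(t-s)$ and the invariance of $w$. Integrating \eqref{mild} against $J^{-1/2}\dd\mu_x$ reduces it to the equation
\[
z=z_\cT+\mathcal Rz,\qquad\mathcal Rz(t,x)=\int\mathbf 1_{\tb\le t}E_{\tb}\,z(t-\tb,\xb)\dd\mu_x.
\]
Since $\p\Sigma$ is compact, there are $R,c>0$ such that the set $\{|p|\le R,\ v\cdot n\ge c\}$ has $\mu_x$-measure at least $c$ for every $x$. On this set $\operatorname{dist}(X_{-s},\p\Sigma)\ge cs-Cs^2$ for small $s$, so $\tb\ge\tau$ for a fixed $\tau>0$. In the norm $\sup m|z|$, the positive operator $\mathcal R$ therefore has norm at most
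\[
\sup_x\int e^{-\nu_0\tb/2}\dd\mu_x\le1-c(1-e^{-\nu_0\tau/2})<1.
\]
Its Neumann series gives existence, uniqueness and positivity. It also gives \eqref{T2}, because $w\sqrt J$ and $\int w^{-1}J^{-1/2}\dd\mu_x$ are bounded. Replacing $\sqrt J$ by $\sqrt J+\zeta\ge0$ keeps $\mathcal R$ positive and changes its norm by $O(\|w\zeta\|_\infty)$.
\end{proof}

If in addition $f_0\in L^2$ and $\sup_t\|G(t)\|<\infty$, then $\sup_{t\le T}\|f(t)\|<\infty$. Indeed, the flow preserves the measure, and the boundary terms in \eqref{mild} are supported within distance $CT$ of $\p\Sigma$.

\section{$L^2$ estimate and macroscopic dissipation estimate}\label{sec:L2}

In this section and the next, $f$ is a mild solution on $[0,T]$ of the linear problem
\begin{equation}\label{lin}
Df+Lf=S,\qquad f|_{\gamma_-}=z_f\sqrt J+r,\qquad f(0)=f_0.
\end{equation}
We assume that $f(t)$ and $S(t)$ are bounded in $\cX$, that $wr$ is bounded, and that
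\begin{equation}\label{compat}
\bP S=0,\qquad\int_{v\cdot n<0}r\sqrt J\,|v\cdot n|\dd p=0.
\end{equation}
We prove the following two estimates.

\begin{proposition}[\textbf{Compact slices}]\label{prop:C}
Assume {\rm(C)} and
\begin{equation}\label{orth}
\iint f\,u[\bp]\sqrt J\dd p\dd x=0\quad\text{for all }u\in\cN
\end{equation}
at $t=0$. There is $\lambda_0\in(0,\nu_0/2]$ such that, for $m=e^{\lambda t}$ with $0\le\lambda\le\lambda_0$,
\[
\sup_{t\le T}m(t)\|f(t)\|\lesssim\|f_0\|+\tn S+\tn r.
\]
\end{proposition}

\begin{proposition}[\textbf{Asymptotically flat slices}]\label{prop:AF}
Assume {\rm(AF)} and $r=0$. For $0\le s\le T$,
\[
\sup_{s\le t\le T}\|f(t)\|^2+\int_s^T\|f\|_*^2\dd t+\int_{s\le t\le T-1}\|f(t+1)-f(t)\|^2\dd t\lesssim\|f(s)\|^2+\int_s^T\|S\|^2\dd t.
\]
\end{proposition}

\subsection{Basic energy estimate}

\begin{lemma}\label{lem:energy}
For $0\le s\le t\le T$,
\begin{equation}\label{energy}
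\|f(t)\|^2+c\int_s^t\|f^\perp\|^2\le\|f(s)\|^2+C\int_s^t\big(\|S\|^2+|r|_{\gamma_-}^2\big).
\end{equation}
In case {\rm(C)}, the integrals in \eqref{orth} do not depend on time.
\end{lemma}

\begin{proof}
The incoming and outgoing fluxes of $J$ agree. By \eqref{compat} and Jensen's inequality,
\[
\int_{\gamma_-}f^2\dd\gamma=\int_{\gamma_+}z_f^2J\dd\gamma+|r|^2_{\gamma_-}\le\int_{\gamma_+}f^2\dd\gamma+|r|_{\gamma_-}^2.
\]
Green's formula, \eqref{gap} and $\iint Sf=\iint Sf^\perp$ now give \eqref{energy}.

For $u\in\cN$, the function $u[\bp]\sqrt J$ is constant along trajectories and is orthogonal to $S-Lf$. If there is a wall, this function is a multiple of $\sqrt J$, and the boundary term in Green's formula vanishes by \eqref{compat}. This proves the second claim.
\end{proof}

\subsection{The macroscopic equations and Korn's inequality}

For $u=(a,b)$ define
\[
\cA u=\big(\nabla_\mu a,\ \tfrac12(\nabla_\mu b_\nu+\nabla_\nu b_\mu)\big).
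\]

\begin{lemma}\label{lem:moments}
Let $U\subset\R\times\Sigma^\circ$ be open. Let $g$ and $G$ be square integrable on the phase space over $U$, with $Dg=G$ in distributions, and write $\bP g=u[\bp]\sqrt J$. Then
\[
\|\cA u\|_{H^{-1}(U)}\lesssim\big\||g^\perp|_2+|G|_2\big\|_{L^2(U)},
\]
with a constant independent of $U$.
\end{lemma}

\begin{proof}
For a pair $Z=(Z_1,Z_2)$ consisting of a one-form and a symmetric two-tensor, set
\[
\psi_Z=\big(Z_1(\bp)+Z_2(\bp,\bp)\big)\sqrt J,\qquad\langle Z,Z'\rangle_x=\int\frac N{p^0}\,\psi_Z\psi_{Z'}\dd p.
\]
This form is positive definite. Indeed, if $\psi_Z=0$, then by homogeneity
\[
Z_1(Y)\sqrt{-\bg(Y,Y)}+Z_2(Y,Y)=0
\]
for all future timelike $Y$. The square root is not a rational function, so $Z_1=0$ and then $Z_2=0$. In coordinates, the matrix of the form is a smooth function of the components of $\bg(x)$. Hence this matrix and its inverse are bounded in $C^1$, uniformly on $\Sigma$.

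Along a geodesic, $\bp$ is parallel and $t$ increases at rate $p^0/N$ per unit of proper time. Since $DJ=0$, it follows that
\begin{equation}\label{DP}
D\big(u[\bp]\sqrt J\big)=\frac N{p^0}\,\psi_{\cA u},\qquad|D\psi_Z|_2\lesssim|\nabla Z|.
\end{equation}
Test the equation with $\psi_Z$, where $Z\in C_c^\infty(U)$. This is justified by inserting a cutoff that depends only on $H$. We obtain
\[
\int_U\langle\cA u,Z\rangle_x=-\int\bP g\,D\psi_Z=\int\big(G\psi_Z+g^\perp D\psi_Z\big),
\]
where the left side is a distributional pairing. The right side is at most $C\||g^\perp|_2+|G|_2\|_{L^2(U)}\|Z\|_{H^1(U)}$. Multiplication by the inverse matrix of $\langle\cdot,\cdot\rangle_x$ is bounded on $H_0^1(U)$, and the lemma follows.
\end{proof}

We next state Korn's inequality at the level of $L^2$; compare \cite{CJ} for the Riemannian inequality in $H^1$. We use Ne\v cas' theorem \cite{Ne,AG}: on a bounded Lipschitz domain in Euclidean space,
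\begin{equation}\label{necas}
\|\phi\|_{H^{-i}}\lesssim\|\phi\|_{H^{-i-1}}+\|\p\phi\|_{H^{-i-1}},\qquad\phi\in H^{-i},\quad i=0,1.
\end{equation}

\begin{lemma}\label{lem:korn}
Let $U=(0,1)\times(\Sigma')^\circ$, where $\Sigma'\subset\Sigma$ is a compact connected smooth domain, or let $U$ be a cube in Minkowski space. The kernel $\mathcal K(U)$ of $\cA$ in $L^2(U)$ is finite-dimensional, and
\begin{equation}\label{korn}
\min_{u_*\in\mathcal K(U)}\|u-u_*\|_{L^2(U)}\le C_U\|\cA u\|_{H^{-1}(U)},\qquad u\in L^2(U).
\end{equation}
If $(a,b)\in\mathcal K(U)$, then $a$ is constant and $b$ is smooth up to the boundary. If moreover $b$ vanishes on a piece of hypersurface in $\overline U$, then $b\equiv0$.
\end{lemma}

\begin{proof}
In a chart put $e_{\mu\nu}=\frac12(\p_\mu b_\nu+\p_\nu b_\mu)$. Then
\[
\p_\lambda\p_\mu b_\nu=\p_\lambda e_{\mu\nu}+\p_\mu e_{\lambda\nu}-\p_\nu e_{\lambda\mu}.
\]
Apply \eqref{necas} to $a$, $b$ and $\p b$ on finitely many coordinate boxes covering $U$. The Christoffel symbols contribute terms of lower order, so
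\[
\|u\|_{L^2(U)}\le C_U\big(\|\cA u\|_{H^{-1}(U)}+\|u\|_{H^{-1}(U)}\big).
\]
The embedding $L^2(U)\subset H^{-1}(U)$ is compact. Hence the kernel is finite-dimensional, and the usual argument by contradiction gives \eqref{korn}.

For a Killing one-form, $\nabla\nabla b$ is a contraction of $b$ with the curvature tensor. Thus $(b,\nabla b)$ is parallel for a smooth connection. It is smooth up to the boundary and is determined by its value at one point. If $b$ vanishes on a hypersurface, then the antisymmetric tensor $\nabla b$ has a kernel of dimension at least three there. It must then vanish, and so $b\equiv0$.
\end{proof}

The space $\mathcal K((0,1)\times\Sigma^\circ)$ in case (C) is finite-dimensional and invariant under $\p_t$. Its elements are therefore exponential polynomials in $t$, and they extend to solutions of $\cA u=0$ on $\R\times\Sigma$. In particular, this space is the restriction of $\cN$ when $\p\Sigma=\emptyset$.

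\subsection{Macroscopic dissipation on compact slices}

\begin{lemma}\label{lem:slab}
Under the assumptions of Proposition \ref{prop:C}, for $0\le t\le T-1$,
\[
\int_t^{t+1}\|f\|^2\lesssim\int_t^{t+1}\big(\|f^\perp\|^2+\|S\|^2+|r|_{\gamma_-}^2\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:energy} and stationarity we may take $t=0$. Denote the right side by $d^2$, and put $U=(0,1)\times\Sigma^\circ$ and $G=S-Lf$. Lemmas \ref{lem:moments} and \ref{lem:korn} provide $u_*=(a_*,b_*)\in\mathcal K(U)$ such that $g=f-u_*[\bp]\sqrt J$ satisfies
\begin{equation}\label{gsmall}
Dg=G,\qquad\int_0^1\big(\|g\|^2+\|G\|^2\big)\lesssim d^2.
\end{equation}
If $\p\Sigma=\emptyset$, then $u_*\in\cN$. By \eqref{orth} we have $\|f\|\le\|g\|$ at each time, and the lemma follows.

Suppose now that $\p\Sigma\ne\emptyset$. In a local trivialization choose an open set $O\times B_0$ with compact closure in $\gamma_-$, where $O\subset\p\Sigma$ and $B_0$ is a ball of momenta. Choose $\tau\le\frac12$ so that the trajectories starting from this set stay in the interior during $(0,\tau]$. Along them,
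\[
g(t,y)=g(t+s,\Phi_sy)-\int_0^sG(t+s',\Phi_{s'}y)\dd s',\qquad0<s<\tau.
\]
Square this identity, average in $s$, and use \eqref{flowout} and \eqref{gsmall}. Since $g=(z_f-a_*-b_*(\bp))\sqrt J+r$ on $\gamma_-$, we get
\[
\int_0^{1/2}\!\!\int_O\int_{B_0}|z_f(t,x)-a_*-b_*(\bp)|^2\dd p\dd S\dd t\lesssim d^2.
\]
The function $1$ and the four components of $\bp$ are linearly independent on $B_0$, uniformly in $x\in O$. Hence $\|b_*\|_{L^2((0,1/2)\times O)}\lesssim d$. By Lemma \ref{lem:korn}, the left side is a norm on the finite-dimensional space of Killing one-forms. So $\|b_*\|_{L^2(U)}\lesssim d$. Finally, $\iint f\sqrt J=0$ and \eqref{gsmall} give $|a_*|\lesssim d$. The lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:C}}]
Let $I(t)=\int_t^{t+1}(\|S\|^2+|r|_{\gamma_-}^2)$. By \eqref{energy} and Lemma \ref{lem:slab},
\[
\|f(t+1)\|^2\le\int_t^{t+1}\|f\|^2+CI(t)\lesssim\int_t^{t+1}\|f^\perp\|^2+I(t).
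\]
Inserting this in \eqref{energy}, we find $c_1>0$ such that
\[
(1+c_1)\|f(t+1)\|^2\le\|f(t)\|^2+CI(t).
\]
As $\Sigma$ is compact, $I(t)\lesssim e^{-2\lambda t}(\tn S+\tn r)^2$. Choose $\lambda_0\le\nu_0/2$ with $e^{2\lambda_0}<1+c_1$. Iteration proves the estimate at integer times, and \eqref{energy} extends it to all times.
\end{proof}

\subsection{Macroscopic dissipation on asymptotically flat slices}

The interplay of the inequalities of Korn and Hardy on unbounded domains is classical in elasticity \cite{KO}. We need a version with data in $H^{-1}$. It imposes no condition at the wall.

\begin{lemma}\label{lem:AFkorn}
Assume {\rm(AF)}. Let $u,d\in L^2(\R\times\Sigma)$ satisfy $\|\cA u\|_{H^{-1}(U)}\le\|d\|_{L^2(U)}$ for every open $U\subset\R\times\Sigma^\circ$. Then
\begin{equation}\label{AFkorn}
\int_\R\Big(\|u(t)\|_{L^2+L^6}^2+\|u(t+1)-u(t)\|_{L^2}^2\Big)\dd t\lesssim\|d\|^2_{L^2(\R\times\Sigma)}.
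\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. A half-space in an end.} Let $\Omega=\R\times\{x_1>R\}$, with $R>R_0+1$ to be chosen. Let $\cA_0$ be the operator $\cA$ of the Minkowski metric. By (AF),
\[
|\cA u-\cA_0u|\le\e_R\frac{|u|}{|x|}\quad\text{on }\Omega,\qquad\e_R\to0\text{ as }R\to\infty.
\]
The constants in this step do not depend on $R$.

Choose $\phi\in C_c^\infty((0,1)^4)$, necessarily of variable sign, with $\int\phi=1$ and $\int y\,\phi(y)\dd y=0$. Define, componentwise,
\[
\bar u(y)=\int\phi(y')\,u(y+y')\dd y',\qquad y=(t,x)\in\Omega.
\]
Only values of $u$ in $\Omega$ enter, and $\bar u\in H^1(\Omega)$. The averaging fixes affine fields, and in particular it fixes the kernel of $\cA_0$.

Tile $\Omega$ by cubes $C_1=y_0+(0,1)^4$, and let $C_2=y_0+(0,2)^4\subset\Omega$. Lemma \ref{lem:korn} on $C_2$ gives
\begin{align*}
\|u-\bar u\|_{L^2(C_1)}+\|\cA_0\bar u\|_{L^2(C_1)}&\lesssim\min_{\cA_0u_*=0}\|u-u_*\|_{L^2(C_2)}\\
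&\lesssim\|\cA_0u\|_{H^{-1}(C_2)}\lesssim\|d\|_{L^2(C_2)}+\e_R\big\|u/|x|\big\|_{L^2(C_2)}.
\end{align*}
Korn's second inequality on a cube of side $\ell$ reads $\|\p\bar u\|_{L^2}\lesssim\|\cA_0\bar u\|_{L^2}+\ell^{-1}\|\bar u\|_{L^2}$. Exhausting $\Omega$ by cubes, we deduce that $\|\p\bar u\|_{L^2(\Omega)}\lesssim\|\cA_0\bar u\|_{L^2(\Omega)}$. Summation over the tiling now yields
\begin{equation}\label{half}
\|u-\bar u\|_{L^2(\Omega)}+\|\p_{t,x}\bar u\|_{L^2(\Omega)}\lesssim\|d\|_{L^2}+\e_R\big\|u/|x|\big\|_{L^2(\Omega)}.
\end{equation}

A ray from the origin that meets $\{x_1>R\}$ does so in an outgoing half-line. On such a half-line, integration by parts gives
\[
\int_{\rho_0}^\infty|\psi|^2\dd\rho\le4\int_{\rho_0}^\infty|\psi'|^2\rho^2\dd\rho
\]
for every $\psi$ vanishing near infinity, with no condition at $\rho_0$. By density, $\|\bar u/|x|\|_{L^2(\Omega)}\lesssim\|\p_x\bar u\|_{L^2(\Omega)}$. So the left side of \eqref{half} controls the finite quantity $\|u/|x|\|_{L^2(\Omega)}$. We fix $R$ so large that the last term in \eqref{half} is absorbed. Then
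\begin{equation}\label{half2}
\|u-\bar u\|_{L^2(\Omega)}+\|\p_{t,x}\bar u\|_{L^2(\Omega)}+\big\|u/|x|\big\|_{L^2(\Omega)}\lesssim\|d\|_{L^2}.
\end{equation}
On the half-space we have $\|\bar u(t)\|_{L^6}\lesssim\|\p_x\bar u(t)\|_{L^2}$ and $\|\bar u(\cdot+1)-\bar u\|_{L^2(\Omega)}\le\|\p_t\bar u\|_{L^2(\Omega)}$. Hence \eqref{AFkorn} holds for the restriction of $u$ to $\Omega$.

The same argument applies to the six half-spaces $\{\pm x_i>R\}$ in each end. Together they cover $\{|x|\ge2R\}$.

\emph{Step 2. The compact part.} Let $\Sigma'$ be $\Sigma$ with the region $\{|x|>2R\}$ removed from each end. For $i\in\mathbb Z$ put $U_i=(i,i+1)\times(\Sigma')^\circ$. By Lemma \ref{lem:korn}, $\|\cdot\|_{L^2(U_i\cap\Omega)}$ is a norm on $\mathcal K(U_i)$. So \eqref{korn} implies
\[
\|u\|_{L^2(U_i)}\lesssim\|d\|_{L^2(U_i)}+\|u\|_{L^2(U_i\cap\Omega)}.
\]
By stationarity the constant is independent of $i$. Summing the squares and using \eqref{half2}, we obtain $\|u\|_{L^2(\R\times\Sigma')}\lesssim\|d\|_{L^2}$. This completes the proof.
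\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:AF}}]
Let $\chi(t)=\max\{0,\min(1,t-s,T-t)\}$. The function $\chi f$, extended by zero to all times, satisfies
\[
D(\chi f)=\chi(S-Lf)+\chi'f.
\]
Write $\bP(\chi f)=u[\bp]\sqrt J$. By Lemma \ref{lem:moments} and \eqref{gap}, Lemma \ref{lem:AFkorn} applies to $u$ with
\[
\|d\|^2_{L^2}\lesssim\int_s^T\big(\|f^\perp\|^2+\|S\|^2\big)+\sup_{[s,T]}\|f\|^2.
\]
The same quantity bounds $\int_s^T\|f-\bP(\chi f)\|^2$, because $1-\chi$ is nonzero only on a part of $[s,T]$ of length at most two. The proposition now follows from \eqref{AFkorn} and \eqref{energy}.
\end{proof}

\section{$L^\infty$ estimate with time decay}\label{sec:Linf}

\begin{proposition}[\textbf{Weighted $L^\infty$ estimate}]\label{prop:inf}
Assume {\rm(C)} or {\rm(AF)}. For every admissible $m$, the solution of \eqref{lin} satisfies
\[
\tn f\lesssim m(0)\|wf_0\|_\infty+\tn S+\tn r+[f]_m,\qquad[f]_m:=\sup_{t\le T}m(t)\int_{\max(0,t-1)}^t\|f(s)\|_*\dd s.
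\]
\end{proposition}

The geometry enters through the following lemma.

\begin{lemma}\label{lem:mix}
For $R\ge1$ and $\e>0$ there is $C_{R,\e}$ such that, for all $x\in\Sigma$ and all bounded Borel functions $\phi\ge0$ on $[0,R]\times\Sigma$, extended by zero outside $\Sigma$,
\[
\int_0^R\int_{|p|\le R}\phi\big(s,X_{-s}(x,p)\big)\dd p\dd s\le\e\sup\phi+C_{R,\e}\int_0^R\|\phi(s)\|_{L^2+L^6}\dd s.
\]
\end{lemma}

\begin{proof}
Let $\Delta(s,x,p)$ be the absolute value of the Jacobian of $p\mapsto X_{-s}(x,p)$.

\emph{Step 1. For fixed $(x,p)$, the zeros of $s\mapsto\Delta$ are isolated.} We recall the classical argument. Near a zero $s_0$, work in canonical coordinates and set $Y=\p_pX_{-s}$ and $Z=\p_pP_{-s}$. Since the flow is symplectic, $Y^{\mathsf T}Z$ is symmetric and $\ker Y\cap\ker Z=\{0\}$. Moreover,
\[
Y'=-H_{px}Y-H_{pp}Z.
\]
Suppose that $Y(s_i)e_i=0$, where $s_i\to s_0$, $s_i\ne s_0$, and $e_i\to e$ are unit vectors. Then $Y(s_0)e=0$, so $e'=Z(s_0)e\ne0$. By symmetry, $e'\cdot Y(s_0)e_i=Y(s_0)e\cdot Z(s_0)e_i=0$. Hence
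\[
0=e'\cdot\frac{Y(s_i)-Y(s_0)}{s_i-s_0}\,e_i\longrightarrow-e'\cdot H_{pp}e'.
\]
This contradicts $H_{pp}>0$.

\emph{Step 2. Uniformity in $x$.} Let $\omega_\delta(x)$ be the measure of
\[
\{(s,p):0\le s\le R,\ |p|\le R,\ \Delta(s,x,p)\le\delta\}.
\]
By Step 1, $\omega_\delta(x)$ decreases to zero as $\delta\to0$. Each $\omega_\delta$ is upper semicontinuous. By Dini's theorem the convergence is uniform on compact sets. In case (AF), as $|x|\to\infty$ the function $\Delta$ converges, uniformly for bounded $(s,p)$, to its Minkowski value $s^3(p^0)^{-5}$. Thus $\limsup_{|x|\to\infty}\omega_\delta(x)\to0$ as $\delta\to0$. In both cases we can fix $\delta$ with $\sup_x\omega_\delta\le\e$.

\emph{Step 3. The nondegenerate region.} For $s\le R$ and $|p|\le2R$, the maps $p\mapsto X_{-s}(x,p)$ are bounded in $C^2$, uniformly in $(s,x)$. By the inverse function theorem, each of them is injective on a ball of fixed radius around every point of $\{|p|\le R,\ \Delta>\delta\}$. Its multiplicity on this set is therefore bounded. The area formula gives
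\[
\int_{|p|\le R,\ \Delta>\delta}\phi(s,X_{-s})\dd p\le C_{R,\delta}\int_{\operatorname{dist}(y,x)\le CR}\phi(s,y)\dd y.
\]
The balls on the right have uniformly bounded volume, so H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:inf}}]
We use Lemma \ref{lem:transport} with $\Lambda=\nu$ and $G=Kf+S$. Put
\[
f_K=\cT[0,Kf,0],\qquad I_0=m(0)\|wf_0\|_\infty+\tn S+\tn r.
\]
Let $\omega\ge0$ be a function on $\{q:(x,q)\in\mathcal P\}$ such that
\begin{equation}\label{omega}
\|\omega\|_{L^1}+\|\omega\|_{L^2}\lesssim1,\qquad\int_{|q|>R}\omega\dd q\lesssim\frac1R\quad\text{for }R\ge1.
\end{equation}
We claim that, for every $\e_1>0$ and uniformly in $t$, $x$ and $\omega$,
\begin{equation}\label{avg}
m(t)\int\omega(q)\,|wf_K|(t,x,q)\dd q\le\e_1\tn f+C_{\e_1}[f]_m.
\end{equation}

By \eqref{kernel}, the functions $q\mapsto|\mathbf k(x,p,q)|w(p)/w(q)$ satisfy \eqref{omega} uniformly in $(x,p)$. Separating large $|q|$ and using the Cauchy--Schwarz inequality on the rest, we get
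\[
|wKf|(t,x,p)\le\e_2\|wf(t)\|_\infty+C_{\e_2}|f|_2(t,x)\quad\text{for every }\e_2>0.
\]
Set $\phi(s,y)=\mathbf 1_{s\le t}\,m(t-s)|f|_2(t-s,y)$, so that $\sup\phi\lesssim\tn f$. The left side of \eqref{avg} is at most
\[
C\e_2\tn f+C_{\e_2}\int_0^\infty\!\!\int\omega(q)\,e^{-\nu_0s/2}\,\phi\big(s,X_{-s}(x,q)\big)\dd q\dd s.
\]
In the double integral, the regions $\{s>R\}$, $\{|q|>R\}$ and $\{\omega>R\}$ contribute at most $CR^{-1}\tn f$, by \eqref{omega}. On the remaining region we apply Lemma \ref{lem:mix} with $\e=R^{-2}$. Since $m$ is nondecreasing,
\[
\int_0^R\|\phi(s)\|_{L^2+L^6}\dd s\le(R+1)[f]_m.
\]
So the double integral is at most $CR^{-1}\tn f+C_R[f]_m$. Choosing first $\e_2$ and then $R$ proves \eqref{avg}.

Apply \eqref{avg} first with $\omega\dd q=w^{-1}J^{-1/2}\dd\mu_x$. This bounds $m|z_{f_K}|$. By \eqref{T1} and \eqref{T2},
\[
\tn{f-f_K}\lesssim I_0+\e_1\tn f+C_{\e_1}[f]_m.
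\]
Apply it next with $\omega=|\mathbf k(x,p,q)|w(p)/w(q)$. This gives $\tn{Kf_K}\le\e_1\tn f+C_{\e_1}[f]_m$. Finally, by \eqref{T1} and \eqref{kernel},
\[
\tn{f_K}\lesssim\tn{Kf}\lesssim\tn{f-f_K}+\tn{Kf_K}.
\]
Adding these bounds and taking $\e_1$ small proves the proposition.
\end{proof}

Under the assumptions of Proposition \ref{prop:C}, Propositions \ref{prop:C} and \ref{prop:inf} together give
\begin{equation}\label{Cfinal}
\tn f\lesssim\|wf_0\|_\infty+\tn S+\tn r,\qquad m=e^{\lambda t},\quad0\le\lambda\le\lambda_0.
\end{equation}

\section{Global existence and large-time behavior}\label{sec:non}

\subsection{Local solutions}

We set $\e_{\rm w}=0$ in the situations of Theorems \ref{thm:C} and \ref{thm:AF}. In the situation of Theorem \ref{thm:wall}, the condition $\theta<\frac12$ gives $\|w\zeta\|_\infty\lesssim\e_{\rm w}$ for small $\e_{\rm w}$. The normalization of $M$ shows that $\zeta$ satisfies the flux condition in \eqref{compat}.

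\begin{lemma}\label{lem:local}
There are $\delta_0,\tau_0,C_0>0$ with the following property. If $F_0\ge0$ and $\|f_0\|_\cX+\e_{\rm w}\le\delta_0$, then \eqref{feq} has a mild solution on $[0,\tau_0]$ with $F\ge0$ and
\begin{equation}\label{localbound}
\sup_{t\le\tau_0}\|f(t)\|_\cX\le C_0(\|f_0\|_\cX+\e_{\rm w}).
\end{equation}
If $\e_{\rm w}\le\delta_0$, mild solutions are unique on every time interval.
\end{lemma}

\begin{proof}
Fix a constant $\Lambda\ge\sup_{x,p}\int B\,(J+w^{-1}\sqrt J)(q)\dd q$, so that $\Lambda\ge\nu_0$. Given $f$, let $\tilde f$ be the solution, provided by Lemma \ref{lem:transport}, of
\[
D\tilde f+\Lambda\tilde f=G(f):=\Lambda f-Lf+\Gamma(f,f),\qquad\tilde f|_{\gamma_-}=z_{\tilde f}(\sqrt J+\zeta)+\zeta,\qquad\tilde f(0)=f_0.
\]
We claim that
\[
\sup_{t\le\tau_0}\|\tilde f\|_\cX\lesssim\|f_0\|_\cX+\e_{\rm w}+\tau_0\sup_{t\le\tau_0}\|G(f)\|_\cX.
\]
The bound on $w\tilde f$ is Lemma \ref{lem:transport}, and in case (C) it implies the bound in $L^2$. In case (AF) we have $\zeta=0$, and Green's formula gives $\|\tilde f(t)\|\le\|f_0\|+\int_0^t\|G(f)\|$. Differences satisfy the same estimate without the first two terms.

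By Lemmas \ref{lem:L} and \ref{lem:G}, $G$ is Lipschitz on the unit ball of $\cX$, and $G(0)=0$. So for suitable $C_0$, $\tau_0$ and $\delta_0\le1/C_0$, the map $f\mapsto\tilde f$ is a contraction of the ball \eqref{localbound}.

Suppose that $f$ lies in this ball and that $F=J+\sqrt Jf\ge0$. Then $\sqrt J+\tilde f$ solves the transport problem with wall profile $\sqrt J+\zeta$, with $r=0$, and with source $J^{-1/2}(\Lambda F+Q(F,F))$. This source is nonnegative by the choice of $\Lambda$. Hence $\sqrt J+\tilde f\ge0$. Starting the iteration at $f=0$, we see that the fixed point satisfies $F\ge0$.

Uniqueness follows by applying Lemma \ref{lem:transport} to the difference of two solutions on successive short intervals.
\end{proof}

By repeated use of Lemma \ref{lem:local}, global existence for small data reduces to the following a priori estimate: there are $\e_0,C_1>0$, independent of $T$, such that every solution on $[0,T]$ with small data satisfies
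\begin{equation}\label{apriori}
\sup_{t\le T}\|f(t)\|_\cX\le\e_0\quad\Longrightarrow\quad\sup_{t\le T}\|f(t)\|_\cX\le C_1(\|f_0\|_\cX+\e_{\rm w}).
\end{equation}
Indeed, if the conclusion holds on $[0,T]$ and the data are small enough, then Lemma \ref{lem:local} extends the solution to $[0,T+\tau_0]$, and the hypothesis holds there.

\subsection{Proof of Theorem \ref{thm:C}}

For $u\in\cN$, the quantity $|u|_\cN^2=\iint u[\bp]^2J\dd p\dd x$ does not depend on $t$. It therefore defines a Euclidean norm on $\cN$ that is invariant under time translations. Since $\cN$ is finite-dimensional, it follows that
\begin{equation}\label{killbound}
\sup_{\R\times\Sigma}|u|\lesssim|u|_\cN.
\end{equation}

Consider the map that sends $u_*\in\cN$ to the linear functional $u\mapsto\iint(J_{u_*}-J)u[\bp]\dd p\dd x|_{t=0}$ on $\cN$. It is smooth near zero. Its derivative at zero is the isomorphism $\cN\to\cN^*$ induced by the inner product. By the inverse function theorem, \eqref{charges} has a unique small solution $u_*$, and $|u_*|_\cN\lesssim\|wf_0\|_\infty$.

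The function $f_*=J^{-1/2}(J_{u_*}-J)$ solves the equation and the boundary condition in \eqref{feq}. By \eqref{killbound} and $\theta<\frac12$,
\[
\sup_t\|wf_*(t)\|_\infty\lesssim\|wf_0\|_\infty.
\]
Suppose that $f$ satisfies the hypothesis of \eqref{apriori}. Then $g=f-f_*$ solves \eqref{lin} with $S=\Gamma(g,f+f_*)$ and $r=0$, and it satisfies \eqref{orth}. By \eqref{Cfinal} and Lemma \ref{lem:G}, with $m=e^{\lambda_0t}$,
\[
\tn g\lesssim\|wf_0\|_\infty+(\e_0+\delta)\tn g.
\]
For small $\e_0$ and $\delta$ the last term is absorbed. This proves both \eqref{apriori} and the exponential decay. \qed

\subsection{Proof of Theorem \ref{thm:AF}}

\emph{Global existence.} Suppose that $f$ satisfies the hypothesis of \eqref{apriori}. Lemma \ref{lem:G} gives $\|\Gamma(f,f)\|\lesssim\e_0\|f\|_*$. For small $\e_0$, the source term in Proposition \ref{prop:AF} is therefore absorbed. With $g(t)=f(t+1)-f(t)$ we obtain
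\begin{equation}\label{AF1}
\sup_{t\le T}\|f(t)\|^2+\int_0^T\|f\|_*^2\dd t+\int_{0\le t\le T-1}\|g\|^2\dd t\lesssim\|f_0\|^2.
\end{equation}
Proposition \ref{prop:inf} and Lemma \ref{lem:G} give, for every admissible $m$ and after a similar absorption,
\begin{equation}\label{AF2}
\tn f\lesssim m(0)\|wf_0\|_\infty+[f]_m.
\end{equation}
For $m=1$ we have $[f]_m\le\sup_t\|f(t)\|$, and \eqref{apriori} follows. So the solution is global, and \eqref{AF1} and \eqref{AF2} hold for all $T$.

\emph{Decay in $L^\infty$.} By stationarity, $g$ solves \eqref{lin} with $r=0$ and $S=\Gamma(g,f+f(\cdot+1))$. Here $\|S\|\lesssim\e_0\|g\|_*$. Proposition \ref{prop:AF} gives, for all $s\ge0$,
\[
\sup_{t\ge s}\|g(t)\|^2+\int_s^\infty\|g\|_*^2\dd t\lesssim\|g(s)\|^2.
\]
In particular $t\|g(t)\|^2\lesssim\int_0^t\|g\|^2$. Together with \eqref{AF1}, this yields
\begin{equation}\label{AF3}
\|g(t)\|^2+\int_t^\infty\|g\|_*^2\lesssim\frac{\|f_0\|^2}{1+t}.
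\end{equation}
For integers $i\ge0$ put $d_i=(\int_i^{i+1}\|f\|_*^2)^{1/2}$ and $e_i=(\int_i^{i+1}\|g\|_*^2)^{1/2}$. Then $|d_{i+1}-d_i|\le e_i$ and $d_i\to0$. By \eqref{AF1} and \eqref{AF3},
\[
d_l^2=\sum_{i\ge l}(d_i^2-d_{i+1}^2)\le2\Big(\sum_{i\ge l}e_i^2\Big)^{1/2}\Big(\sum_{i\ge l}d_i^2\Big)^{1/2}\lesssim\frac{\|f_0\|^2}{(1+l)^{1/2}}.
\]
The weight $m(t)=(1+\nu_0^{-1}+t)^{1/4}$ is admissible, and we have just shown that $[f]_m\lesssim\|f_0\|$. Now \eqref{AF2} gives the stated rate.

\emph{Decay in $L^2$.} The iteration in Lemma \ref{lem:local}, with $\Gamma$ omitted, solves \eqref{lin} with $S=r=0$ for all data in $\cX$ and all times. By \eqref{energy}, the solution operators extend to a semigroup $\cU(t)$ of contractions on $L^2$. Estimates \eqref{AF1} and \eqref{AF3} hold for this semigroup, and they extend to all data in $L^2$ by density.

If $\cU(1)\phi=\phi$, then $\|\cU(t)\phi\|_*$ is periodic and square integrable in $t$, so $\phi=0$. A contraction of a Hilbert space has the same fixed vectors as its adjoint. Hence the range of $\cU(1)-I$ is dense. By \eqref{AF3}, $\cU(t)\phi\to0$ for every $\phi$ in this range, and therefore for every $\phi\in L^2$.

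Applying \eqref{energy} to $f(t)-\cU(t-s)f(s)$, we conclude that, for every $s$,
\[
\limsup_{t\to\infty}\|f(t)\|^2\lesssim\int_s^\infty\|\Gamma(f,f)\|^2\dd t\lesssim\int_s^\infty\|f\|_*^2\dd t.
\]
The right side tends to zero as $s\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:wall}}

\emph{Proof of (i) and (ii).} A solution with $\iint\sqrt Jf_0=0$ satisfies \eqref{lin}, \eqref{compat} and \eqref{orth}, with $S=\Gamma(f,f)$ and $r=(1+z_f)\zeta$. Estimate \eqref{Cfinal} with $m=1$ gives
\[
\tn f\lesssim\|wf_0\|_\infty+\tn f^2+\e_{\rm w}(1+\tn f).
\]
This proves \eqref{apriori}, and so the solution is global and remains small.

Let $f$ and $\tilde f$ be two such solutions. Their difference $g$ solves \eqref{lin} with $S=\Gamma(g,f+\tilde f)$ and $r=z_g\zeta$. In \eqref{Cfinal} both terms are absorbed, which leaves
\begin{equation}\label{contract}
\|w(f-\tilde f)(t)\|_\infty\lesssim e^{-\lambda_0t}\|w(f-\tilde f)(0)\|_\infty.
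\end{equation}
Take $f_0=0$ and $\tilde f=f(\cdot+\tau)$ with arbitrary $\tau>0$. Then \eqref{contract} shows that $wf(t)$ converges uniformly to a limit $wf_s$ of size $O(\e_{\rm w})$. Passing to the limit in \eqref{mild} for $f(\cdot+\tau)$ as $\tau\to\infty$, we see that $f_s$ is a stationary solution. Positivity and the particle number are preserved in the limit. This proves (i). For $\delta'$ small compared with $\delta$, statement (ii) is \eqref{contract} with $\tilde f=f_s$.

\emph{Proof of (iii).} If $\Theta_{\rm w}$ is constant, then the multiple of $e^{-H/\Theta_{\rm w}}$ with the same particle number as $J$ is a stationary solution. Its perturbation has size $O(\e_{\rm w})$, so it equals $F_s$ by (ii).

Conversely, suppose that $F_s=e^{u[\bp]}$ almost everywhere, with $u=(a,b)$ independent of $t$. By (i), $\log F_s$ is bounded on $\{|p|\le1\}$, so $u$ is bounded. Since $Q(F_s,F_s)=0$, the function $\log F_s$ is constant along almost every trajectory. Thus $D(u[\bp]\sqrt J)=0$, and Lemma \ref{lem:moments} gives $\cA u=0$. By Lemma \ref{lem:korn}, $a$ is constant and $b$ is a Killing one-form, smooth up to the wall.

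By \eqref{flowout}, the incoming trace of $F_s$ is $e^{u[\bp]}$. Comparison with \eqref{bc} shows that
\[
b=\varphi\,\bg(\xi,\cdot)\quad\text{on }\R\times\p\Sigma,\qquad\varphi=1/\Theta_{\rm w}.
\]
In particular $\varphi$ is smooth. For $Y$ tangent to $\p\Sigma$, the Killing equations for $b$ and $\xi$ give
\[
0=(\nabla_Yb)(\xi)+(\nabla_\xi b)(Y)=-V^2\,Y\varphi.
\]
So $\varphi$ equals a constant $\varphi_1$ on a given component of $\p\Sigma$. The Killing one-form $b-\varphi_1\bg(\xi,\cdot)$ vanishes on that component of the wall. By Lemma \ref{lem:korn} it vanishes identically. Hence $\varphi=\varphi_1$ on every component, and $\Theta_{\rm w}$ is constant. \qed

\end{document}
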